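\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\V}{\mathbb V}\newcommand{\T}{\mathbb T}
\newcommand{\q}{\mathfrak q}\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\NS}{\operatorname{NS}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ov}{\overline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Theta one-forms and the sign of central derivatives}
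\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert newform of parallel weight two over a totally real field of odd degree. Let $\chi$ be a Hecke character of a CM extension, of type $1$ or $(z/\bar z)^{\pm1}$ at each infinite place, such that $L(s,\pi\times\chi)$ is self-dual with root number $-1$. We prove that $L'(1/2,\pi\times\chi)\ge0$, with no condition on ramification. In particular $L'(f,2)\ge 0$ for every CM newform $f$ of weight four, trivial character and odd sign. The proof combines a Hodge index inequality for one-cycles with a height formula.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The formula of Gross and Zagier \cite{GZ,YZZ1} has a consequence for which no analytic proof is known: the central derivative is non-negative, because it is a N\'eron--Tate height. The arithmetic Gan--Gross--Prasad conjecture \cite{GGP} replaces points by cycles of higher codimension, and W.~Zhang's arithmetic fundamental lemma \cite{Z} supplies the main local identity for it. However, even a complete height formula would leave the sign undetermined. On the geometric side the sign is the subject of the Hodge index conjecture of Beilinson and Gillet--Soul\'e \cite{Be,GS}. On the analytic side it is predicted by the Riemann hypothesis.

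The goal of this paper is to determine the sign for a class of $L$-functions whose motives have Hodge level three, and so are not motives of points on abelian varieties. Let $F$ be a totally real field of \emph{odd} degree, for example $\Q$. Let $E/F$ be a CM extension with quadratic character $\eta_E$.

\begin{theorem}\label{main}
Let $\pi$ be a cuspidal representation of $\GL_2(\A_F)$ of parallel weight two, with central character $\omega_\pi$ of finite order. Let $\chi$ be a Hecke character of $E$ such that $\omega_\pi\cdot\chi|_{\A_F^\times}=1$ and
\[
\chi_v(z)=(z/\bar z)^{m_v},\qquad m_v\in\{-1,0,1\},\qquad v\mid\infty .
\]
If the root number of $L(s,\pi\times\chi)=L(s,\pi_E\otimes\chi)$ is $-1$, then $L'(1/2,\pi\times\chi)\ge0$.
\end{theorem}

The case where all $m_v=0$ follows from the Gross--Zagier formula. Over $\Q$, the new case is the convolution of a form of weight two with a CM form of weight three.

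\begin{theorem}\label{hecke}
Let $\varrho$ be a Hecke character of $E$ with $\varrho|_{\A_F^\times}=\eta_E$ and $\varrho_v(z)=(z/|z|)^{k_v}$, $k_v\in\{\pm1,\pm3\}$, for $v\mid\infty$. If its root number is $-1$, then $L'(1/2,\varrho)\ge0$. In particular, $L'(f,2)\geq0$ for every CM newform $f\in S_4(\Gamma_0(N))$ of sign $-1$.
\end{theorem}

Let us describe the two halves of the proof. The first is geometric (Theorem \ref{index}). For a curve in an abelian variety we show that the height of its component in $H^1\otimes H^1\otimes H^1$ is non-negative when two of the factors have complex multiplication. We measure a cycle by the least N\'eron--Tate height of the curves that represent it. From two representing curves $D_1,D_2$ we cut out a third in $D_1\times D_2$ by a small section. Complex multiplication allows us to combine maps with the coefficient $\sqrt{-1}$, and this makes the new curve strictly better if the height of the cycle is negative. That contradicts minimality.

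The second half is a height formula (Theorem \ref{formula}). On a unitary Shimura curve, theta series from $\U(1)$ give one-forms with complex multiplication. The Hecke projector onto such a form restricts on the diagonal to a combination of fixed point cycles, the CM cycles of \cite[\S7]{Z}. After a projection at one auxiliary prime, we identify this restriction with a period of the generating series of special divisors. The intersection number of two of them is then a period of the derivative of an Eisenstein series on $\U(2,2)$ over a torus. This torus lies in two different subgroups,
\[
\U(W_1\oplus W_1^-)\times\U(W_2\oplus W_2^-)\qquad\text{and}\qquad \U(W_1\oplus W_2)\times\U(W_1^-\oplus W_2^-).
\]
On the first, the Eisenstein series is controlled by Liu's arithmetic inner product formula for $\U(1,1)$, which holds for all ramification \cite{L1,L2}. On the second, the doubling method produces $L'(1/2,\pi\times\chi)$. No new computation of local intersection numbers is required.

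We do not prove the Hodge index conjecture in general. Our inequality is not strict, it needs two CM factors, and it does not reach $|m_v|\ge2$. The parity of $[F:\Q]$ is used to obtain a Shimura curve whose quaternion algebra is split at every finite place.

We now point out some earlier work. Non-negativity of central \emph{values} is due to Guo for $\GL_2$ \cite{Guo}, and to Lapid--Rallis for all symplectic representations \cite{LR}. For derivatives, Yun--Zhang \cite{YuZ} deduce positivity from the Riemann hypothesis, and Goldfeld--Huang \cite{GH} prove it for a positive proportion of a family. The height studied in Part 1 is that of the Gross--Schoen cycle, in the form given by S.-W.~Zhang \cite{SZ}. Its non-negativity is conjectured in \cite{SZ} and \cite[Conj.~1.1]{Gu}; for generic positivity in families see Gao--Zhang \cite{GaZ}. Theorem \ref{formula} is a version, for two dihedral forms, of the Gross--Kudla conjecture \cite{GK}, which Yuan--Zhang--Zhang treat under ramification hypotheses \cite{YZZ2}. Liu \cite{L4} has recently proposed another arithmetic interpretation of such derivatives.

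Several ideas are borrowed. The factorization of the Kudla--Millson form is from Bergeron--Millson--Moeglin \cite{BMM}. A relation between Poincar\'e bundles and special divisors appears in \cite{L3}. Absorbing error terms into coherent Eisenstein series follows \cite{YZZ1,L2}. The perturbation of a bundle of height zero is the variational principle of Szpiro--Ullmo--Zhang and Yuan \cite{Y}. Finally, as in \cite[\S13]{Z}, we compare only the easy Fourier coefficients and recover the others by modularity.

\subsection{Notation}
Adelic line bundles are integrable, have real or complex coefficients, and are written additively; see \cite{YZ}. On a projective variety of dimension $d$ over $\ov\Q$, a product of $d+1$ of them is an arithmetic intersection number, normalized to be independent of the field of definition. For a product of $d$ of them, $\deg$ is the geometric degree. We write $\mathbf 1$ for the constant bundle of arithmetic degree one. We use the projection formula, the non-negativity of products of nef bundles, and the following two facts.
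\begin{itemize}
\item[(A1)] If $M$ is represented by a divisor $\Gamma$ with Green functions $g_v$, and $\Omega$ is a product of $d$ bundles, then $\Omega\cdot M=\Omega\cdot\Gamma+\sum_v\int g_v\,c_1(\Omega)_v$ \cite{CLT}. In particular $\Omega\cdot\Gamma\le\Omega\cdot M$ if all $g_v\ge0$ and the factors of $\Omega$ are nef.
\item[(A2)] Let $M$ be nef on an irreducible variety, with $\deg M^d>0$. If $\epsilon<M^{d+1}/((d+1)\deg M^d)$, then $M-\epsilon\mathbf 1$ is represented by an effective $\R$-divisor with all $g_v\geq0$ \cite{Y,YZ}.
\end{itemize}

\part{Geometric theory}

\section{Kernels on abelian varieties}

Let $A$ be an abelian variety over $\ov\Q\subset\C$. A \emph{positive kernel of rank $r$} is a class
\[
\beta=\frac i2\sum_{k=1}^r\varepsilon_k\,p_1^*u_k\wedge p_2^*\ov u_k\quad\text{lying in }\NS(A\times A)_\C ,
\]
where the $u_k$ are independent one-forms, each holomorphic ($\varepsilon_k=1$) or antiholomorphic ($\varepsilon_k=-1$). A polarization identifies $\beta$ with a positive hermitian element of $\End(A)_\C$. We call $\beta$ \emph{simple} if this element is a multiple of a primitive idempotent. By diagonalization, every positive kernel is a sum of simple ones. A kernel of rank one is simple.

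We give classes on abelian varieties their canonical symmetric adelic structure. For a projective variety $Y$ put $A(Y)_\C=\mathrm{Mor}(Y,A)\otimes\C$. The pull-back $\beta(x,y)=(x,y)^*\beta$ is biadditive. We extend it to $A(Y)_\C$, linearly in $x$ and antilinearly in $y$. Then $\beta(y,x)=\ov{\beta(x,y)}$. The bundle $\beta(x,x)$ is nef, being the pull-back of a semipositive class on a power of $A$.

\begin{lemma}\label{contract}
Let $D$ be a curve and $x\in A(D)_\C$. Consider two of the above bundles, each having $x$ in one slot and a variable independent of $D$ in the other. Their Deligne pairing along $D$ is the canonical bundle whose class is the integral of their product over $D$. In particular, if $\beta$ is simple of rank $r$, then
\[
\langle\beta(y,x),\beta(x,y')\rangle_D=-r^{-1}\deg\beta(x,x)\cdot\beta(y,y').
\]
\end{lemma}
\begin{proof}
Take the two projections of $A\times A$ for the other variables. The pairing is biadditive in them, so $[n]^*$ multiplies it by $n^2$, and it is canonical. For simple $\beta$ it is a multiple of $\beta$. Thus the matrix $\frac i2\int_Dx^*u_k\wedge\ov{x^*u_l}$ equals $t\operatorname{diag}(\varepsilon_k)$ for some $t$. The multiple is then $-t$, and $\deg\beta(x,x)=rt$.
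\end{proof}

\begin{lemma}\label{alt}
If $\alpha$ has rank one, then inside any intersection number the product $\alpha(x,y)\alpha(x',y')$ is alternating in $(x,x')$ and in $(y,y')$.
\end{lemma}
\begin{proof}
The product is invariant under the simultaneous exchange. By polarization it therefore suffices to prove that $\alpha(x,x)^2$ is numerically trivial. So let $L$ be a semipositive class of rank one on an abelian variety $A'$ of dimension $g$, with polarization $M$. Up to a scalar, $L=p^*M$ for a symmetric idempotent $p\in\End(A')_\R$ of rank one. Put $M'=(1-p)^*M$.

For a homomorphism $f\colon A'\times A'\to A'$, the product $(f^*M)^{g+1}$ is numerically trivial, by the projection formula and $M^{g+1}=0$. This condition is polynomial in $f$, so it holds for $f=(sp,1-p)$ with $s\in\R$. Here $f^*M=s^2p_1^*L+p_2^*M'$. Hence $p_1^*L^2\cdot p_2^*M'^{\,g-1}$ is numerically trivial. Given $Y\to A'$ and a product $\Omega$ of bundles on $Y$, intersect with $p_1^*\Omega\cdot p_2^*M$ on $Y\times A'$. We get $(L^2\Omega)\deg(M'^{\,g-1}M)=0$, and the second factor is positive.
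\end{proof}

Fix positive kernels $\alpha,\gamma,\beta$. A \emph{triple} on $Y$ is an element $(a,c,b)\in A(Y)_\C^3$. We write $L_a=\alpha(a,a)$, $L_c=\gamma(c,c)$ and $L_b=\beta(b,b)$. The following scaling argument is also used in \cite{Gu}.

\begin{lemma}\label{flat}
Let $(a,c,b)$ be a triple on $Y$, with $d=\dim Y\ge2$, and let $(a_0,c_0,b_0)$ be a triple on a curve $D_0$. For nef $M_1,\dots,M_{d-2}$ on $Y$, the measure on $Y\times D_0$ defined by $\alpha(a,a_0)\gamma(c,c_0)\beta(b,b_0)M_1\cdots M_{d-2}$ vanishes at every place.
\end{lemma}
\begin{proof}
For $t>0$ we have $\alpha(a,a_0)=\frac14\sum_{k=0}^3i^kL_{ta+i^ka_0/t}$, and the average of these four nef bundles is $t^2L_a+t^{-2}L_{a_0}$. The same holds for $\gamma$ and $\beta$. So the total variation of the measure is at most the degree of the product of the three averages with the $M_j$. A non-zero term in this degree has exactly one factor from $D_0$, so the degree is $O(t^2)$. Let $t\to0$.
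\end{proof}

\section{A Hodge index inequality}

A \emph{system} $D$ is a formal positive real combination of smooth connected projective curves, each with a triple. It is \emph{irreducible} if it involves only one curve. A singular curve is replaced by its normalization. Put
\[
h(D,D_0)=-\,\alpha(a,a_0)\,\gamma(c,c_0)\,\beta(b,b_0)\cdot[D\times D_0].
\]
This is a hermitian form on the complex span of all systems. Let $\mathcal V$ be the quotient by its radical, and let $[D]\in\mathcal V$ be the class of $D$. The class is trilinear in the triple.

\begin{theorem}\label{index}
Suppose that $\alpha$ and $\gamma$ have rank one and are defined by holomorphic forms $u$ and $u'$. Then $h$ is positive semidefinite, for every positive kernel $\beta$.
\end{theorem}

Since $h$ is linear in $\beta$, we assume for the rest of this section that $\beta$ is simple, of rank $r$.

\subsection{Sizes}
For a system put $d_a=\deg L_a$, and define $d_c,d_b$ likewise. Put
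\[
H=L_aL_c,\qquad K=L_aL_b+L_cL_b,\qquad N=\sqrt{d_bH},\qquad N'=\sqrt{d_c\,L_aL_b}+\sqrt{d_a\,L_cL_b}.
\]
Multiplying $a$, $c$, $b$ or the multiplicities by $t>0$ multiplies $[D]$, $N$ and $N'$ by $t$.

We say that $z\in\mathcal V$ has \emph{size at most $(s,s')$} if, for every $\delta>0$, we can write $z=\sum[D_k]$ with $D_k$ irreducible, $\sum N(D_k)\le s+\delta$ and $\sum N'(D_k)\le s'+\delta$. By the Cauchy--Schwarz inequality, the class of any system $D$ has size at most $(N(D),N'(D))$. Size bounds pass to limits taken inside a finite-dimensional subspace of $\mathcal V$; all limits of classes below are of this kind. Let $\|z\|$ be the infimum of $\sum N(D_k)$ over all decompositions of $z$. This is a seminorm.

A system is \emph{non-degenerate} if $d_ad_cd_b>0$, and \emph{balanced} if $d_a=d_c=d_b=1$. For non-degenerate $D$ and any $t>0$, rescaling gives a balanced system with invariants $t[D],tN,tN'$. A balanced system satisfies $N^2=H$ and $K\le N'^2\le2K$. Every system is a limit of non-degenerate ones, together with its class, $N$ and $N'$. Indeed, pass to covers admitting a map $x$ whose differences generate $A$, divide the multiplicities by the degrees, and add $\delta x$ to $a$, $c$ and $b$.

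The group $\Lambda=\{(\zeta_1,\zeta_2,\zeta_3)\in\mu_{12}^3:\zeta_1\zeta_2\zeta_3=1\}$ acts on triples and preserves all the invariants above. Our constructions on a product $D_1\times\dots\times D_n$ will be averaged over $\Lambda^n$. Expand an intersection number into monomials in the bundles $\alpha(a_j,a_k)$, and so on. The \emph{charge} of a monomial at $D_k$ is the vector that counts the occurrences of $a_k,c_k,b_k$ in first slots, minus those in second slots. All entries that occur below have absolute value at most $3$. So averaging retains exactly the monomials whose charge at each $D_k$ is a multiple of $(1,1,1)$. A monomial that does not involve some factor $D_k$ contributes zero.

\subsection{Two curves}
\begin{lemma}\label{two}
There is an absolute constant $C_0$ with the following property. Let $D_1,D_2$ be irreducible and balanced, with invariants $H_k,K_k$. Let $0<\eta\le1$ and $\delta>0$. Put $\theta=2+\eta+i(2+\eta/r)$. Then there is a system $\Gamma$ with
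\begin{gather*}
[\Gamma]=\theta[D_1]+i\ov\theta[D_2],\qquad d_b(\Gamma)=4+2\eta,\\
H(\Gamma)\le4(H_1+H_2)+4\eta\Re h(D_1,D_2)+C_0\eta^2(H_1+H_2+K_1+K_2)+\delta .
\end{gather*}
\end{lemma}
\begin{proof}
On $D_1\times D_2$ consider the triples
\[
(a',c',b')=(a_1+ia_2,\ c_1+ic_2,\ b_1-ib_2),\qquad(a'',c'',b'')=(a_1-a_2,\ c_1-c_2,\ b_1+b_2),
\]
and the nef bundle $M=L_{a''}+L_{c''}+\eta L_{b''}$. Put $\rho_k=\frac i2\int_{D_k}a_k^*u\wedge\ov{c_k^*u'}$, so that $|\rho_k|\le1$. The product of two holomorphic forms on a curve is zero, and hence
\[
\deg(L_{a'}L_{c'})=\deg(L_{a''}L_{c''})=2-2\Re(\rho_1\ov\rho_2)=:p .
\]
Multiplying $a_2$ and $b_2$ by inverse phases, we may assume $\rho_1\ov\rho_2\in e^{i\pi/12}\R_{\ge0}$. Then $p\ge2-2\cos(\pi/12)$, and this remains true after the action of $\Lambda^2$.

Put $x=L_{a''}L_{c''}L_{b''}$. The bundle $2L_{a_1}+2L_{a_2}-L_{a''}$ is nef, and similarly for $c$ and $b$. Thus $0\le x\le 8(H_1+H_2+K_1+K_2)$. We also have $M^3\ge6\eta x$ and $\deg M^2=2p+O(\eta)$. Apply (A2) with $\epsilon$ slightly less than $2\eta x/\deg M^2$. By (A1) we get an effective divisor $\Gamma$ in the class of $M$ such that
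\[
L_{a'}L_{c'}\cdot\Gamma\le L_{a'}L_{c'}(L_{a''}+L_{c''})+\eta L_{b''}(L_{a'}L_{c'}-L_{a''}L_{c''})+O(\eta^2x)+\delta .
\]
Give $\Gamma$ the triple $(a',c',b')$, and average over $\Lambda^2$.

By Lemma \ref{alt}, $L_{a'}L_{a''}=2L_{a_1}L_{a_2}$, and likewise for $c$. So the first term averages to $4(H_1+H_2)$. In the second term the monomials of charge zero cancel. The monomial $\alpha(a_1,a_2)\gamma(c_1,c_2)\beta(b_1,b_2)=-h(D_1,D_2)$ has coefficient $\eta((-i)^2-1)=-2\eta$, and so does its conjugate. This proves the bound for $H(\Gamma)$. In $\deg(L_{b'}M)$ the diagonal terms give $4+2\eta$, and the two remaining terms cancel.

By (A1) and Lemma \ref{flat}, $h(\Gamma,D_0)$ is the average of $-\alpha(a',a_0)\gamma(c',c_0)\beta(b',b_0)M$. Five slots of each monomial are filled from $D_1$ and $D_2$. In a surviving monomial, one of these curves has charge $(1,1,1)$, and the other fills two slots belonging to the same kernel. Suppose that $D_1$ has charge $(1,1,1)$. If both slots of $D_2$ lie in $M$, the coefficient of $h(D_1,D_0)$ is $2+\eta$. If only one does, Lemma \ref{contract} gives $i$, $i$ and $i\eta/r$ for $\alpha$, $\gamma$ and $\beta$ respectively. The sum is $\theta$. If $D_2$ has charge $(1,1,1)$, the four coefficients are $i(2+\eta)$, $1$, $1$ and $\eta/r$, with sum $i\ov\theta$.
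\end{proof}

\begin{corollary}\label{crude}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, if $z_k$ has size at most $(s_k,s_k')$, then
\[
|h(z_1,z_2)|\le(C_\epsilon s_1+\epsilon s_1')(C_\epsilon s_2+\epsilon s_2').
\]
\end{corollary}
\begin{proof}
It suffices to treat irreducible non-degenerate systems. Multiply $a_2$ by a phase so that $h(D_1,D_2)\le0$. In the balanced case, the inequality $H(\Gamma)\ge0$ gives
\[
|h(D_1,D_2)|\le\sum_{k=1,2}\bigl((\eta^{-1}+C_0)N(D_k)^2+C_0\eta N'(D_k)^2\bigr).
\]
Apply this to $t[D_1]$ and $t^{-1}[D_2]$, minimize over $t$, and take $\eta$ small.
\end{proof}

\subsection{Three curves}
The next construction controls $K$ without increasing $H$.

\begin{lemma}\label{three}
Let $D$ be a balanced system, possibly reducible. Then $[D]$ is a limit of classes of balanced systems $\Gamma$ with
\[
\limsup H(\Gamma)\le H(D),\qquad\limsup K(\Gamma)\le\tfrac34K(D)+H(D)+|h(D,D)|.
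\]
\end{lemma}
\begin{proof}
Let $\zeta=e^{2\pi i/3}$. On $D^3$ put
\[
M_1=L_{\sum a_j},\qquad M_2=L_{\sum\zeta^jc_j},\qquad (a',c',b')=\Bigl(\sum\zeta^ja_j,\ \sum\zeta^{2j}c_j,\ \sum b_j\Bigr).
\]
Add to $M_1$ and $M_2$ a small multiple of a fixed arithmetically ample bundle. Cut by the two resulting bundles in turn, using (A2) on each irreducible component, and average over $\Lambda^3$. By (A1) and Lemma \ref{flat}, the limiting class and degrees are those computed with $M_1M_2$, and the limiting heights are at most those computed with $M_1M_2$.

Write $\{j,k,l\}=\{1,2,3\}$. For the class, let the $k$-th curve have charge $(1,1,1)$, let the $j$-th fill two slots of $\alpha$, and let the $l$-th fill two slots of $\gamma$. Lemma \ref{contract} gives the coefficient $(\zeta^k-\zeta^j)(\zeta^{2k}-\zeta^{k+l})=3$. So the class is $18[D]$.

Next expand $M_1L_{a'}$ and $M_2L_{c'}$ by Lemma \ref{alt}. All the $2\times2$ minors that occur have absolute value $\sqrt3$. Counting the surviving monomials gives
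\[
d_{a'}=d_{c'}=9,\qquad d_{b'}=6,\qquad M_1M_2L_{a'}L_{c'}=54\,H .
\]
In $M_1M_2L_{a'}L_{b'}$ the monomials of charge zero give $9(2L_aL_b+L_cL_b+2H)$. There are six others, each of absolute value $3|h(D,D)|$. The same holds with $a$ and $c$ exchanged.

Now divide the class by $18$ and balance. The new $H$ is at most $6\cdot54H/18^2=H$. The new $K$ is at most $81(3K+4H+4|h(D,D)|)/18^2$, as claimed.
\end{proof}

\begin{proposition}\label{reset}
There is a constant $C$ such that every $z\in\mathcal V$ has size at most $(\|z\|,C\|z\|)$, and $|h(z_1,z_2)|\le C\|z_1\|\|z_2\|$.
\end{proposition}
\begin{proof}
Let $D$ be a system, and put $y=|h(D,D)|^{1/2}$. Iterating Lemma \ref{three} shows that $[D]$ has size at most $(N,\sqrt8(N+y))$. Corollary \ref{crude} gives $y\le C_\epsilon N+\epsilon\sqrt8(N+y)$. Taking $\epsilon=1/6$, we find $y=O(N)$. This proves the first assertion. The second follows from Corollary \ref{crude}.
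\end{proof}

\subsection{Proof of Theorem \ref{index}}
Suppose that $h(z,z)<0$. By Proposition \ref{reset} we may normalize $\|z\|=1$. For small $\delta>0$ write $z=\sum[D_k]$ with $D_k$ irreducible, $\sum N(D_k)\le1+\delta$ and $\sum N'(D_k)\le C+1$. We may arrange that the degenerate $D_k$ contribute at most $\delta$ to $\sum N(D_k)$.

Call $D_k$ \emph{good} if it is non-degenerate and $N'(D_k)<RN(D_k)$. The other terms contribute at most $(C+1)/R+\delta$ to $\sum N(D_k)$. Let $z_0$ be the sum of the good classes, and let $s$ be the sum of their $N$. By Proposition \ref{reset} we can fix $R$, independently of small $\delta$, so that $h(z_0,z_0)\le0$ and $s\ge1/2$.

After rescaling, $z_0/s=\sum w_k[D_k]$, where $w_k>0$, $\sum w_k=1$, and each $D_k$ is balanced with $H=1$ and $K\le R^2$. Apply Lemma \ref{two} to every ordered pair $(D_k,D_l)$, and add the results with weights $w_kw_l$. The resulting system has class $(1+i)(4+\eta+\eta/r)z_0/s$. Hence
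\[
\|z_0/s\|^2\le\frac{(4+2\eta)\bigl(8+2C_0(1+R^2)\eta^2\bigr)}{2(4+\eta+\eta/r)^2}=1-\frac\eta{2r}+O_R(\eta^2).
\]
So $\|z_0\|\le(1-\epsilon)s$, with $\epsilon>0$ depending only on $R$ and $r$. It follows that $1=\|z\|\le1+\delta-\epsilon/2$, which is false for small $\delta$. \qed

\part{Automorphic theory}

\section{Shimura curves and theta one-forms}

\subsection{The curves}
Let $\V$ be the hermitian space of rank two over $\A_E$ that is positive definite at all infinite places and split at all finite places. It is incoherent because $[F:\Q]$ is odd. Let $X=(X_K)$ be the associated tower of Shimura curves over $E$, compactified if $F=\Q$, with its action of $\U(\V_f)$ \cite{L2}. From now on $K$ denotes a sufficiently small level. At an embedding $\iota\colon E\to\C$, the curve is uniformized by the nearby space, which has signature $(1,1)$ at $\iota$.

We write $\langle\ ,\ \rangle$ for $\vol(K)$ times the arithmetic intersection pairing on $X_K$. Let $J$ be the Jacobian of $X_K$. Let $j\in J(X_K)_\Q$ be the map $x\mapsto x-\xi$, where $\xi$ is the Hodge class of degree one on the component of $x$. The map $j$ commutes with Hecke correspondences.

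Weil representations of the groups $\U(W)$ paired with $\V$ are defined with the trivial splitting character. At infinite places we always use the Gaussian, or the corresponding Schwartz form. Put $G_1=\U(1,1)$. For $\Psi\in\mathcal S(\V_f)$ let $Z(g,\Psi)$ be the generating series of special divisors. It is a holomorphic automorphic form of weight two on $G_1$, with values in $\Pic(X_K)_\C$ modulo cusps \cite{L1}. At $\iota$ its class is represented by the Kudla--Millson form $\theta^\iota_{\rm KM}(g,\Psi)$ \cite{KM}.

\subsection{Theta one-forms}
Let $W_1$ be a skew-hermitian line over $E$. Let $S_1$ be the finite part of the Weil representation of $\U(W_1)\times\U(\V)$, where the splitting over $\U(\V)$ is chosen so that $\U(\V_\infty)$ fixes the Gaussian. Let $\nu_1$ be an automorphic character of $\U(W_1)$ with the infinity type of the Gaussian. Let $\sigma_1$ be the space of $\nu_1$-coinvariants of $S_1$. We use the following facts; see \cite{BMM}, \cite[\S4 and App.~D]{L3} and \cite{Ro}.
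\begin{itemize}
\item[(T1)] The representation $\sigma_1$ is irreducible. If $v$ is split or $\nu_{1,v}=1$, then $\sigma_{1,v}$ is a constituent of a unitary principal series.
\item[(T2)] For each $\iota$, the theta series $\theta^\iota(t,\phi)$, with $t\in\U(W_1)(\A_F)$ and $\phi\in S_1$, is a one-form on $X_\iota$. It is holomorphic ($\varepsilon_\iota=1$) or antiholomorphic ($\varepsilon_\iota=-1$) according to the sign of $W_1$ at $\iota$. Its $\nu_1$-component $a^\iota(\phi)$ embeds $\sigma_1$ in $H^1(X_\iota,\C)$, where $\sigma_1$ has multiplicity one.
\item[(T3)] Identify $G_1=\U(W_1\oplus W_1^-)$, with $\U(W_1)^2(F_\infty)$ as maximal compact subgroup. Identify $S_1\otimes\ov S_1$ with $\mathcal S(\V_f)$ by the partial Fourier transform, under which the inner product becomes evaluation at $0$. With the Schwartz forms suitably normalized,
\[
\theta^\iota_{\rm KM}\bigl((t,t'),\phi\otimes\ov{\phi'}\bigr)=-\tfrac i2\,\varepsilon_\iota\,\theta^\iota(t,\phi)\wedge\ov{\theta^\iota(t',\phi')}.
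\]
This factorization holds for hermitian spaces of any rank.
\end{itemize}
For $\Psi\in S_1\otimes\ov S_1$, let $Z_1(\Psi)$ be the integral of $Z((t,t'),\Psi)\,\ov{\nu_1(t)}\nu_1(t')$ over $[\U(W_1)]^2$.

\begin{lemma}\label{alg}
There are classes $\alpha_{\phi,\phi'}\in\NS(J\times J)_\C$ whose realization at every $\iota$ is $\frac i2\varepsilon_\iota\,p_1^*a^\iota(\phi)\wedge p_2^*\ov{a^\iota(\phi')}$.
\end{lemma}
\begin{proof}
By (T3), the Petersson product of $a^\iota(\phi)$ and $a^\iota(\phi')$ is $-\deg Z_1(\phi\otimes\ov{\phi'})$. It thus defines an inner product on $\sigma_1^K$ that is independent of $\iota$. Take a Hecke correspondence that acts on $\sigma_1^K$ by $\phi''\mapsto(\phi'',\phi')\phi$, and by zero on the other constituents of $H^1$. By multiplicity one, minus its $H^1\otimes H^1$ component is the required class.
\end{proof}

Put $P_1(\phi\otimes\ov{\phi'})=\alpha_{\phi,\phi'}(j,j)$. This defines an equivariant map from $S_1\otimes\ov S_1$ to adelic line bundles on $X$.

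\subsection{Comparison with special divisors}
Fix a finite place $\q$ of $F$ that splits in $E$, with residue field $\mathbb F_q$. Then $\U(\V_\q)=\GL_2(F_\q)$. Let $e$ be the idempotent of $\GL_2(O_\q)$ that projects onto the cuspidal representations of $\mathrm{PGL}_2(\mathbb F_q)$. It kills the functions on any $\GL_2(O_\q)$-set in which each point is fixed by a conjugate of the integral unipotent subgroup, and also their twists by characters of the determinant. In particular it kills:
\begin{itemize}
\item principal series;
\item the span of the cusps, and the functions on the set of components of $X$;
\item the Weil representation of $\GL_1\times\GL_3$ on $\mathcal S(F_\q^3)$, restricted to $\GL_2$.
\end{itemize}
The Weil representation of $G_1(F_\q)\times\U(\V_\q)$ is $\mathcal S(\mathrm M_2(F_\q))$. Vectors fixed by $e$ are supported on invertible matrices, and generate supercuspidal representations of both groups.

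\begin{proposition}\label{pic}
If $\Psi=e\Psi$, then $Z_1(\Psi)=-P_1(\Psi)$ in $\Pic(X)_\C$.
\end{proposition}
\begin{proof}
We work over $\C$. Let $Y$ be the tower of Shimura surfaces for the sum of $\V$ and a totally positive hermitian line. Let $\mathcal R\subset\Pic(X)_\C$ be spanned by the cusps and by the restrictions of $\Pic^0$ of the toroidal compactifications of $Y$. These compactifications have the same $H^1$ as $Y$, and $H^1(Y)$ is a sum of Weil representations coming from $\U(1)$; see \cite{GR} and \cite[\S4]{L3}. Thus $e\mathcal R=0$. Since $Z_1+P_1$ is equivariant, it suffices to show that it takes values in $\mathcal R$.

The integral defining $Z_1$ is a finite average. So $Z_1(\phi\otimes\ov{\phi'})=Z(1,\phi_\natural\otimes\ov{\phi'_\natural})$, where $\phi_\natural,\phi'_\natural$ are the corresponding averages. Choose a Schwartz function $\phi^\perp$ for the extra line whose theta series equals $1$ at the identity. Let $a_Y,a'_Y$ be the theta one-forms on $Y$ attached to $\phi_\natural\otimes\phi^\perp$ and $\phi'_\natural\otimes\phi^\perp$ at $t=1$. Let $Z_Y$ be the value at $g=1$ of the corresponding generating series. By the pull-back formula, $a_Y$, $a_Y'$ and $Z_Y$ restrict on $X$ to $a(\phi)$, $a(\phi')$ and $Z_1(\phi\otimes\ov{\phi'})$.

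Consider the morphism of Hodge structures
\[
H^1(Y)\otimes H^1(Y)\longrightarrow H^2(Y)\oplus\bigl(H^1(X)\otimes H^1(X)\bigr)
\]
given by cup product and restriction. By (T3) it sends $\frac i2\varepsilon_\iota\,a_Y\otimes\ov{a'_Y}$ to $(-[Z_Y],\alpha_{\phi,\phi'})$, which is a complex combination of Hodge classes. The source is semisimple, so this element is also the image of a complex combination of Hodge classes. Such a combination is a divisor class on the square of the Albanese variety of $Y$. Let $P_Y$ be its pull-back to the diagonal, under any Albanese map.

Then $Z_Y+P_Y$ is homologically trivial, so its restriction to $X$ lies in $\mathcal R$. On each component of $X$, the Albanese map differs by a translation from a homomorphism composed with $j$. Hence $P_Y|_X-P_1(\phi\otimes\ov{\phi'})$ lies in $\mathcal R$ as well.
\end{proof}

\subsection{Reduction}
The geometric components of $X$ are Shimura curves for a quaternion algebra that is split at all finite places. Fix a place of $\ov\Q$ over a finite place $v$ of $F$. The special fibers of the models with Drinfeld level structure are unions of Igusa curves \cite{KaM,Ca1}. We call the corresponding points of the Berkovich curve $X_K^{\rm an}$ the \emph{Igusa points}. They are permuted by $\U(\V_f)$. At infinite level, $\mathrm{SU}(\V_f)=\SL_2(\A_{F,f})$ acts on them as on a union of copies of $\mathbb P^1(F_v)$.

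The vanishing cycles of these models involve only forms that are square integrable at $v$ \cite{Ca2}. Thus the part of $H^1$ that is of principal series type at $v$ comes from the Igusa curves.

\begin{lemma}\label{igusa}
The classes $\alpha_{\phi,\phi'}$ come from a quotient $A_1$ of $J$ with good reduction over $\ov\Q$. Suppose that $v$ is split or $\nu_{1,v}=1$. Then the map $X_K\to A_1$ contracts every component of a semistable model other than the Igusa curves. Moreover, $P_1(e\Psi)$ has zero curvature over $v$.
\end{lemma}
\begin{proof}
Let $A_1$ be the quotient whose $H^1$ is the sum of the Galois conjugates of $\sigma_1^K$. By multiplicity one it has complex multiplication, and hence good reduction. Under the hypothesis on $v$, (T1) shows that its $H^1$ comes from the Igusa curves. This gives the second assertion. So the curvature of $P_1(\Psi)$ is a measure on the Igusa points that depends equivariantly on $\Psi$, and $e$ kills all such measures.
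\end{proof}

\section{The kernel identity}

Let $\Psi_1,\Psi_2\in e\mathcal S(\V_f)$. The class $Z(g,\Psi_k)$ has a unique $e$-invariant lift to $\Pic(X_K)_\C$, and this lift has degree zero on each component. Metrize it with curvature $\theta^\iota_{\rm KM}(g,\Psi_k)$ at each $\iota$, and zero curvature at the finite places. Call the result $\widehat Z(g,\Psi_k)$, and put
\[
\mathcal K(g_1,g_2)=\langle\widehat Z(g_1,\Psi_1),\widehat Z(g_2,\Psi_2)\rangle .
\]
By the theorem of Faltings and Hriljac, $-\mathcal K$ is the sum of the N\'eron--Tate pairing of the two classes and the Dirichlet pairings of their curvatures. If $F=\Q$, the curvature forms are cuspidal on $X$, hence rapidly decreasing, and the pairing is defined as in \cite{Bo}.

Let $\Phi$ be the standard Siegel--Weil section on $G_2=\U(2,2)$ attached to $\Psi_1\otimes\Psi_2$, and let $\mathcal E(s,g,\Phi)$ be its Eisenstein series. It vanishes at $s=0$, since $\V$ is incoherent. We restrict it to the block diagonal subgroup $G_1\times G_1$.

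At a split place, the local degenerate principal series at $s=0$ is irreducible. Hence $\mathcal E'(0,\cdot,\Phi)$ is equivariant in $\Psi_1\otimes\Psi_2$ at such places.

We recall the doubling method \cite{HKS,GQT,L1}. For a cuspidal representation $\sigma$ of a unitary group of rank two, the $\sigma$-component of the restricted Eisenstein series is
\begin{equation}\label{double}
\frac{L(s+\frac12,\sigma)}{b(s)}\prod_vZ_v^\natural(s,\sigma_v,\Phi_v).
\end{equation}
Here $b(0)>0$, $L(s,\sigma)$ is the $L$-function of the base change, and the $Z_v^\natural$ are the normalized local zeta integrals. The functional $Z^\natural_v(0,\sigma_v,\cdot)$ is non-zero on the sections coming from a hermitian plane if and only if $\sigma_v$ has a non-zero theta lift to that plane. At a non-split place this happens for exactly one plane.

\begin{theorem}[Liu]\label{liu}
There is a constant $\varkappa>0$, depending only on $E/F$ and the Haar measures, with the following properties.
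\begin{itemize}
\item[(a)] Let $t_1,t_2\in F^\times$ be such that every hermitian matrix $T$ with diagonal $(t_1,t_2)$ is non-singular. Consider the terms of $\sum_T\mathcal E'_T(0,(g_1,g_2),\Phi)$ in which an archimedean Whittaker function is differentiated. Their sum is $\varkappa$ times the archimedean intersection number of the special divisors of indices $t_1$ and $t_2$, equipped with Kudla's Green functions.
\item[(b)] Let $\sigma$ be a holomorphic cuspidal representation of $G_1$ of weight two, all of whose local theta lifts to $\V$ are non-zero. Then the $\sigma$-component of $\mathcal E'(0,(g_1,g_2),\Phi)$ equals that of $-\varkappa\,\langle Z(g_1,\Psi_1),Z(g_2,\Psi_2)\rangle_{\rm NT}$.
\end{itemize}
\end{theorem}
Part (a) is the archimedean comparison of \cite[\S4]{L1}; see also \cite[\S15]{LZ}. Part (b) is the kernel form of the arithmetic inner product formula \cite{L2}. It is proved by comparing $\mathcal E'$ with the intersection pairing place by place, which is why the constant is the same. The sign of $\varkappa$ can be read off at a good inert prime, where it is the sign $(-1)^n$ of \cite{LZ} with $n=2$.

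\begin{proposition}\label{kernel}
Suppose that $\Psi_1\otimes\Psi_2$ is factorizable at the non-split places. Let $\Sigma$ be a finite set of non-split finite places outside which the data at non-split finite places are unramified. For $v\in\Sigma$ there is a section $\Phi_v^-$, depending only on $\Phi_v$, such that on $G_1\times G_1$
\[
\mathcal E'(0,\cdot,\Phi)=\varkappa\,\mathcal K+\sum_{v\in\Sigma}\mathcal E(0,\cdot,\Phi_v^-\otimes\Phi^v).
\]
\end{proposition}
\begin{proof}
Let $v\in\Sigma$. Choose a compact open subgroup $U\subset G_1(F_v)$ such that $U\times U$ fixes $\Phi_v$. The Weil representation of the anisotropic plane $V_v^-$ is admissible for $G_1(F_v)$. So only finitely many $\sigma_v$ with $U$-fixed vectors lift to $V_v^-$. For each of them, the zeta integral maps the sections coming from $V_v^-$ onto an irreducible representation of $G_1(F_v)^2$, and these representations are pairwise non-isomorphic. Hence there is a $U\times U$-invariant section $\Phi_v^-$, coming from $V_v^-$, with
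\[
Z_v^\natural(0,\sigma_v,\Phi_v^-)=\tfrac d{ds}\big|_{s=0}Z_v^\natural(s,\sigma_v,\Phi_v)
\]
for all of them. For every other $\sigma_v$ the left side vanishes.

Let $\Delta$ be the difference of the two sides of the asserted identity. In each variable it generates a supercuspidal representation at $\q$, so it is cuspidal.

We claim that $\Delta$ is holomorphic. The values $\mathcal E(0,\cdot,\Phi_v^-\otimes\Phi^v)$ are holomorphic. Suppose that $t_1t_2\in F^\times$ is not a norm from $E$. Then Theorem \ref{liu}(a) applies, and the two special divisors are disjoint on $X$. With Kudla's Green functions, they represent the Fourier coefficients of the $\widehat Z(g_k,\Psi_k)$ at the infinite places. (For $F=\Q$, these Green functions decay exponentially at the cusps because $t_k\ne0$.) So the archimedean terms cancel in the $(t_1,t_2)$-th coefficient of $\Delta$. The other terms are multiples of holomorphic Whittaker functions.

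Let $\Delta_0$ be the result of applying a lowering operator to $\Delta$, and then taking the $t_2$-th coefficient in the second variable at a fixed $g_2$. This is a cuspidal function on $G_1$ whose Fourier coefficients are supported on one class of $F^\times/\Nm E^\times$. Decompose it under the center. Each piece defines a cuspidal function on $\GL_2(\A_F)$ whose Whittaker function is supported on the elements with determinant in one coset of $\Nm\A_E^\times$. At almost all inert places $w$, the Whittaker function therefore vanishes at $\operatorname{diag}(\varpi_w,1)$. So every constituent has Hecke eigenvalue zero at these places, and is isomorphic to its twist by $\eta_E$. Such a representation is a principal series at the split place $\q$. Thus $\Delta_0=0$, which proves the claim.

It remains to show that $\Delta$ has no component along a holomorphic cuspidal $\sigma$ of weight two. At infinite places $\sigma$ lifts only to the positive definite plane. So the curvature forms have no $\sigma$-component, and only the N\'eron--Tate part of $\mathcal K$ matters. If all the local lifts of $\sigma$ to $\V$ are non-zero, we apply Theorem \ref{liu}(b), and the correction terms vanish. Otherwise $Z$ has no $\sigma$-component. If the lift vanishes at exactly one place $v$, then $v\in\Sigma$, and by \eqref{double} the $v$-th correction term cancels $\mathcal E'$, while the others vanish. If it vanishes at two or more places, all terms vanish.
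\end{proof}

\section{The height formula}

A \emph{datum} consists of two pairs $(W_1,\nu_1)$ and $(W_2,\nu_2)$ as in \S4.2, such that:
\begin{itemize}
\item[(D1)] $W=W_1\oplus W_2$ is definite at some infinite place;
\item[(D2)] at each non-split finite place $v$, either $\nu_{1,v}=1$ or $\nu_{2,v}=1$.
\end{itemize}
Put $T=\U(W_1)\times\U(W_2)$ and $\nu=\nu_1\otimes\nu_2$. We write $\alpha$ and $\gamma$ for the classes of Lemma \ref{alg} attached to $W_1$ and $W_2$. By (D1) we can choose the embedding $\ov\Q\subset\C$ so that both kinds of theta one-forms are holomorphic. The space $S=S_1\otimes S_2$ is the finite part of the Weil representation of $\U(W)\times\U(\V)$.

Let $\Pi=\pi_E\otimes\chi$ be as in Theorem \ref{main}. It is tempered, and $L(1/2,\Pi)=0$. We will use that an automorphic representation of a unitary group of rank two has a base change \cite{Ro}, which is determined by its components at almost all split places \cite{Ra}.

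Let $\T$ be the spherical Hecke algebra of $\U(\V)$ at the split places outside a large finite set. On spherical vectors in $S$ it acts through the Hecke algebra of $\U(W)$. Under this correspondence, $\Pi$ determines a character $\lambda$ of $\T$. Let $\beta$ be the positive kernel on $J$ such that $-\beta$ is the $H^1\otimes H^1$ component of the Hecke projector onto the $\lambda$-eigenspace. For $\phi=\phi_1\otimes\phi_2$ and $\phi'=\phi_1'\otimes\phi_2'$ with factors fixed by $K$, put
\[
h_\Pi(\phi,\phi')=-\vol(K)\ \alpha_{\phi_1,\phi_1'}(j_1,j_2)\,\gamma_{\phi_2,\phi_2'}(j_1,j_2)\,\beta(j_1,j_2)\cdot[X_K\times X_K],
\]
where $j_k=j\circ p_k$. By the projection formula this is independent of $K$. It extends to a $\U(\V_f)$-invariant hermitian form on $S$, which factors through $\sigma_1\otimes\sigma_2$. By \cite[Th.~2.3.5]{SZ} it computes heights of components of the Gross--Schoen cycle of $X_K$, although we will not need this. Theorem \ref{index} gives
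\begin{equation}\label{pos}
h_\Pi(\phi_1\otimes\phi_2,\ \phi_1\otimes\phi_2)\ge0 .
\end{equation}

On the analytic side, put $\mathcal P(f)=\int_{[T]}f(t)\ov{\nu(t)}\,dt$, and
\[
\ell_\Pi(\phi,\phi')=\frac1{b(0)}\sum_{\pi'}\sum_{f,f'}\mathcal P(f)\ov{\mathcal P(f')}\prod_v\int^\natural_{\U(W_v)}(\omega(g)\phi_v,\phi'_v)\,\ov{(\pi'_v(g)f_v,f'_v)}\,dg .
\]
Here $\pi'$ runs over the automorphic representations of $\U(W)$ with base change $\Pi$, and $f,f'$ run over an orthonormal basis of pure tensors. The integrals are the normalized zeta integrals at $s=0$. They converge absolutely, and their normalizing factors are positive. They are positive semidefinite \cite{HLS}, and at a finite place they are non-zero exactly when $\pi'_v$ lifts to $\V_v$. So $\ell_\Pi$ is a positive semidefinite invariant form on $\sigma_1\otimes\sigma_2$.

\begin{theorem}\label{formula}
For every datum, $\varkappa\,h_\Pi=L'(1/2,\Pi)\,\ell_\Pi$.
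\end{theorem}

For the proof we introduce two more forms on $S$. Regard $\phi\otimes\ov{\phi'}$ as an element of $\mathcal S(\V_f^2)$, with section $\Phi$ on $G_2=\U(W\oplus W^-)$. Put
\begin{align*}
\mathcal A(\phi,\phi')&=\int_{[T]^2}\mathcal E'(0,(t,t'),\Phi)\,\ov{\nu(t)}\nu(t')\,dt\,dt',\\
\mathcal B(\phi,\phi')&=\bigl\langle P_1(\phi_1\otimes\ov{\phi_1'}),\ P_2(\phi_2\otimes\ov{\phi_2'})\bigr\rangle .
\end{align*}
The characters of $\T$ that come from unitary representations form a compact metrizable space. By the Stone--Weierstrass theorem, there are $T_n\in\T$ that are uniformly bounded on this space and converge pointwise to the characteristic function of $\{\lambda\}$.

\begin{lemma}\label{limA}
We have $\lim_n\mathcal A(T_n\phi,\phi')=L'(1/2,\Pi)\,\ell_\Pi(\phi,\phi')$. If $\mathcal E'(0,\cdot,\Phi)$ is replaced by $\mathcal E(0,\cdot,\Phi_v^-\otimes\Phi^v)$, the limit is zero.
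\end{lemma}
\begin{proof}
By (D1), $[\U(W)]$ is compact. The restriction of either Eisenstein series to $[\U(W)]^2$ is smooth, so its spectral expansion converges absolutely and uniformly. By equivariance at split places, $T_n$ multiplies each term by its eigenvalue. In the limit, only the $\pi'$ with base change $\Pi$ remain. The Siegel parabolic stabilizes the diagonal of $W\oplus W^-$, and $\Phi((g,1))=(\omega(g)\phi,\phi')$ at $s=0$. Now use \eqref{double} and $L(1/2,\Pi)=0$.
\end{proof}

\begin{lemma}\label{limB}
We have $\lim_n\mathcal B(T_n\phi,\phi')=h_\Pi(\phi,\phi')$.
\end{lemma}
\begin{proof}
Take $\phi,\phi'$ as in the definition of $h_\Pi$, and put $\Omega=\alpha_{\phi_1,\phi_1'}(j_1,j_2)\,\gamma_{\phi_2,\phi_2'}(j_1,j_2)$. Then $\mathcal B(T_n\phi,\phi')=\vol(K)\,\Omega\cdot[T_n]$, where $[T_n]$ is the Hecke correspondence, viewed as a cycle on $X_K\times X_K$.

The class of the diagonal is the sum of $-\beta_{\rm id}(j_1,j_2)$ and, on each component, classes pulled back from the two factors. Here $\beta_{\rm id}$ is the kernel attached to the identity of $J$. Choose metrics on the pulled back classes, and let $g_w$ be the resulting Green functions of the diagonal. Apply $T_n$ in the first variable, and let $\beta_n$ be the resulting class on $J\times J$.

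The Deligne pairing of the two factors of $\Omega$ along either projection is trivial. This follows from Lemma \ref{contract}, because the product of two holomorphic forms is zero. So the pulled back classes do not contribute, and (A1) gives
\[
\Omega\cdot[T_n]=-\,\Omega\cdot\beta_n(j_1,j_2)-\sum_w\int\bigl((T_n\otimes1)g_w\bigr)\,c_1(\Omega)_w .
\]
Clearly $\beta_n\to\beta$. We show that the local terms tend to zero.

Let $w$ be archimedean. Then $c_1(\Omega)_w$ is either zero or the product of a smooth two-form on each factor. The operators $T_n$ converge strongly on $L^2(X_{K,w}(\C))$ to the projection onto the $\lambda$-eigenspace. This eigenspace is zero. Indeed, an eigenfunction would generate a representation that is spherical at $w$, with base change a twist of $\Pi$ or of its dual. But the parameter of $\Pi$ at $w$ is that of a discrete series.

Let $w$ be finite, and take a semistable model. By Lemma \ref{igusa}, both factors of $\Omega$ come from line bundles on the square of the model. So $c_1(\Omega)_w$ is supported on the points given by products of two components, with mass the degree of $\Omega$ on that product. At places of good reduction this degree is zero, as it is on the generic fiber. At the finitely many other places, (D2) and Lemma \ref{igusa} show that only pairs of Igusa curves carry mass. The algebra $\T$ acts on the functions on Igusa points through one-dimensional automorphic representations. These are not tempered, so $T_n\to0$ on this finite-dimensional space.
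\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Let $x_\q,y_\q$ be the Satake parameters of $\pi$ at $\q$. The Rankin--Selberg square of the adjoint lift of $\pi_E$ has a pole at $s=1$. Hence $|1+x_\q/y_\q+y_\q/x_\q|\ge1/2$ for infinitely many split $\q$. Choose such a $\q$, with $q$ large, at which all data are unramified. Let $\tau$ be the theta lift of $\Pi_\q$ to $\U(\V_\q)$. It is a unitary unramified principal series, with the same ratio of Satake parameters up to inversion.

At $\q$, the form $\ell_\Pi$ factors in each variable through the maximal $\tau$-isotypic quotient of $\sigma_{1,\q}\otimes\sigma_{2,\q}$. The same is true of $h_\Pi$. To see this, note that applying a Hecke operator of any level at $\q$ to $\phi$ amounts to composing $\beta$ with it, and that the $\lambda$-eigenspace of $H^1(X)$ is $\tau$-isotypic. By uniqueness of trilinear forms \cite{Pr}, the quotient in question is $\tau$ itself. Let $\ell_\q$ be the pull-back of its inner product. Then
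\[
h_\Pi=\ell_\q\otimes h^\q,\qquad\ell_\Pi=\ell_\q\otimes\ell^\q
\]
for some forms $h^\q,\ell^\q$ away from $\q$.

View all our forms as linear functionals of $\Psi_1\otimes\Psi_2\in(S_1\otimes\ov S_1)\otimes(S_2\otimes\ov S_2)$, and suppose that $\Psi_k=e\Psi_k$. By Proposition \ref{pic} and (T3), the $\nu_k$-period of $\widehat Z(\cdot,\Psi_k)$ has the same underlying class and the same archimedean curvatures as $-P_k(\Psi_k)$. At each finite place, at least one of $P_1(\Psi_1)$ and $P_2(\Psi_2)$ has zero curvature, by (D2) and Lemma \ref{igusa}. Both have degree zero. It follows that the $\nu$-period of $\mathcal K$ over $[T]^2$ is $\mathcal B(\Psi_1\otimes\Psi_2)$.

Proposition \ref{kernel} therefore expresses $\mathcal A-\varkappa\mathcal B$ as a sum of periods of the series $\mathcal E(0,\cdot,\Phi_v^-\otimes\Phi^v)$. Take $\T$ prime to $\q$. Applying $T_n$ to the variable in $S$ then changes neither the $e$-invariance nor the sections $\Phi_v^-$. By Lemmas \ref{limA} and \ref{limB},
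\[
\varkappa\,h_\Pi(\Psi_1\otimes\Psi_2)=L'(1/2,\Pi)\,\ell_\Pi(\Psi_1\otimes\Psi_2).
\]
By Lemma \ref{local} below, we can choose the $e$-invariant components at $\q$ so that $\ell_\q$ is non-zero on them. The other components are arbitrary. Hence $\varkappa h^\q=L'(1/2,\Pi)\ell^\q$, and the theorem follows.
\end{proof}

\part{Proof of the main theorems}

\section{Choice of the datum}

By the theorem of Tunnell and Saito \cite{Tu,Sa}, for each place $v$ there is a unique quaternion algebra $B_v\supset E_v$ such that $\pi_v^{B_v}\otimes\chi_v$ has a non-zero $E_v^\times$-invariant functional. The number of ramified places is odd, because the root number is $-1$. An infinite place is ramified exactly when $m_v=0$.

Change the invariant at all the infinite places, whose number is odd. We obtain a quaternion algebra $B=E\oplus E\mathbf j$ over $F$, which is definite at $v\mid\infty$ exactly when $m_v\neq0$. Here conjugation by $\mathbf j$ induces the non-trivial automorphism of $E$. Let $\pi^B$ be the Jacquet--Langlands transfer of $\pi$.

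\begin{proposition}\label{almost}
Theorem \ref{main} holds in each of the following cases:
\begin{itemize}
\item[(i)] $\pi\not\cong\pi\otimes\eta_E$;
\item[(ii)] some $m_v$ is zero;
\item[(iii)] $B$ is ramified at a finite place that is inert in $E$.
\end{itemize}
\end{proposition}
\begin{proof}
By \cite{YZZ1} we may assume that some $m_v\neq0$. It suffices to find a datum with $\ell_\Pi\ne0$. Indeed, a non-zero semidefinite form is positive on some vector $\phi_1\otimes\phi_2$, and we can then apply Theorem \ref{formula} and \eqref{pos}.

Choose a non-zero pure tensor $f_0\in\pi^B$ as follows. At each non-split finite place it transforms under $E_v^\times$ by $\chi_v^{-1}$. At each infinite place where $B$ is split it has weight $\pm2$. We would like to have $f_0(1)\ne0$, after translating $f_0$ at split places.

Suppose that this cannot be achieved. By strong approximation and the equivariance of $f_0$, the function $f_0$ then vanishes on the kernel of $\eta_E\circ\Nm$. So $f_0\cdot(\eta_E\circ\Nm)=-f_0$, and we are not in case (i). In cases (ii) and (iii), the place $v_0$ in question satisfies $\eta_{E,v_0}(\Nm\mathbf j)=-1$. Replace $f_0$ by its translate under $\mathbf j\in B_{v_0}^\times$. The new function does not vanish identically on the kernel, so the same argument now gives $f_0(1)\ne0$. The replacement changes the sign of the weight at $v_0$, or changes $\chi_{v_0}^{-1}$ to its Galois conjugate.

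Let $W$ be the left $E$-vector space $B$, with a skew-hermitian multiple of its norm form. Put $W_1=E\mathbf j$ and $W_2=E$. Then
\[
\U(W)=\{(b,x)\in B^\times\times E^\times:\Nm b=\Nm x\}/F^\times,
\]
acting by $w\mapsto xwb^{-1}$. The subgroups $\U(W_1)$ and $\U(W_2)$ consist of the elements $(t,t)$ and $(t,\ov t)$ respectively. The function $f(b,x)=f_0(b)\chi(x)$ is an automorphic form on $\U(W)$, and all its constituents have base change $\Pi$. At each non-split finite place, $f$ is invariant under $\U(W_{1,v})$ or $\U(W_{2,v})$.

At an infinite place with $m_v\ne0$, the form $f$ transforms by $\det^{m_v}$. If $m_v=0$, it is a lowest vector, of type $(\pm1,\mp1)$ under $T(F_v)$, in a discrete series. In either case this is the type of the Gaussian for one of the two signs of the form on $W_v$. We scale $W$ by an element of $F^\times$ to obtain these signs.

Since $f(1)\ne0$, Fourier expansion on $[T]$ gives a character $\nu$ with $\mathcal P(f)\neq0$. This character defines a datum. Let $\pi'$ be a constituent in which the component of $f$ has non-zero period.

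Let $v$ be a non-split finite place. If $\pi'_v$ lifted to the anisotropic plane $V_v^-$, then the trivial character of $\U(W_{1,v})$ or $\U(W_{2,v})$ would occur in the Weil representation for $V_v^-$. This is impossible: the trivial character first occurs in dimension $0$ in the split tower, and hence in dimension $4$ in the other \cite{HKS}. So $\pi'_v$ lifts to $\V_v$. At split places the lift is always non-zero, and at infinite places the Gaussian generates $\pi'_v$. Thus the term of $\pi'$ in $\ell_\Pi$ is non-zero. All the terms are semidefinite, so $\ell_\Pi\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
Choose two inert places $v_1,v_2$ of large residue characteristic at which $\varrho$ is unramified. We take a Hecke character $\varrho'$ with $\varrho'|_{\A_F^\times}=\eta_E$, with weights $k_v'=k_v-2\operatorname{sgn}k_v$, and with conductor exponent one at $v_1$. It exists because the components of an automorphic character of $\U(1)$ can be prescribed at all non-split places, if almost all are trivial.

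The local root number at $v_2$, for an additive character trivial on $F_{v_2}$, changes sign with the parity of the conductor exponent \cite{GGP}. So we can arrange that $\varrho'$ has root number $+1$. After a quadratic twist that is trivial at $v_1$, we have $L(1/2,\varrho')\ne0$ \cite{FH}. By \cite{Guo} this value is positive.

Write $\varrho/\varrho'=\psi/\psi^c$, where $\psi_v(z)=(z/|z|)^{\operatorname{sgn}k_v}$ for $v\mid\infty$. Let $\pi$ be the automorphic induction of $\psi$, and put $\chi=\varrho/\psi$. This pair satisfies the hypotheses of Theorem \ref{main}, and
\[
L(s,\pi\times\chi)=L(s,\varrho)L(s,\varrho').
\]
The representation $\pi_{v_1}$ is supercuspidal of depth zero, up to twist. Its transfer to the division algebra contains a character of $E_{v_1}^\times$ that agrees with $\psi_{v_1}$ on units. The central character forces this character to be $\chi_{v_1}^{-1}$. So $B$ is ramified at $v_1$, and Proposition \ref{almost}(iii) gives $L'(1/2,\varrho)L(1/2,\varrho')\ge0$.
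\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{almost}(i), we may assume that $\pi$ is induced from a character $\psi$ of $E$. Then $L(s,\pi\times\chi)=L(s,\psi\chi)L(s,\psi^c\chi)$. Both characters restrict to $\eta_E$ and have weights in $\{\pm1,\pm3\}$. The factor of sign $-1$ has non-negative central derivative by Theorem \ref{hecke}. The other factor has non-negative central value by \cite{Guo}.
\end{proof}

\appendix
\section{A local computation}

Let $\sigma_1,\sigma_2,\tau$ be unitary unramified principal series of $\GL_2(F_\q)$, such that the central character of $\tau$ is the product of the other two. Let $z$ be the ratio of the Satake parameters of $\tau$. Let $\ell_\q$ be the pull-back of the inner product under a non-zero equivariant map $\sigma_1\otimes\sigma_2\to\tau$. We regard it as a functional on $(\sigma_1\otimes\ov\sigma_1)\otimes(\sigma_2\otimes\ov\sigma_2)$.

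\begin{lemma}\label{local}
If $|1+z+z^{-1}|\ge1/2$ and $q$ exceeds an absolute constant, then $\ell_\q$ is non-zero on $e(\sigma_1\otimes\ov\sigma_1)\otimes e(\sigma_2\otimes\ov\sigma_2)$.
\end{lemma}
\begin{proof}
Realize the three representations on $\mathbb P^1(F_\q)$, with its $\GL_2(O_\q)$-invariant distance $|x,y|$. The map is given by the integrable kernel
\[
|x,y|^{s_3-1/2}\,|x,w|^{s_2-1/2}\,|y,w|^{s_1-1/2},\qquad s_k\in i\R,\quad q^{-s_1-s_2}=z^{\pm1}.
\]
For $x,y,w\in\mathbb P^1(\mathbb F_q)$, the mean of this kernel over the three residue discs has the form
\[
m(x,y,w)=1+A\,\delta_{xy}+A'\delta_{xw}+A''\delta_{yw}+G\,\delta_{xy}\delta_{xw}.
\]
Rescaling a residue disc gives $A=q^{1/2-s_3}(1+o(1))$ and $G=q^{3/2-s_1-s_2-s_3}(1+o(1))$, uniformly as $q\to\infty$. On characteristic functions of residue discs, $\ell_\q$ is a positive multiple of $\sum_wm(x,y,w)\ov{m(x',y',w)}$.

The permutation representation of $\mathrm{PGL}_2(\mathbb F_q)$ on pairs of points contains cuspidal representations. Let $u(x,x')\neq0$ belong to one of them. It vanishes on the diagonal, and its sum over either variable is zero. The functions $u$ and $\ov u$ define $e$-invariant elements of $\sigma_1\otimes\ov\sigma_1$ and $\sigma_2\otimes\ov\sigma_2$. In
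\[
\sum u(x,x')\,\ov{u(y,y')}\,m(x,y,w)\,\ov{m(x',y',w)},
\]
a term survives only if it contains $\delta_{xy}\delta_{x'y'}$ and does not force $x=x'$. So the sum equals
\[
\bigl((q+1)|A|^2+2\Re(\ov AG)\bigr)\sum|u|^2=q^2\bigl(1+z+z^{-1}+o(1)\bigr)\sum|u|^2\ne0.\qedhere
\]
\end{proof}

\end{document}
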